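# Yang–Mills Flows with Non-Unique Uhlenbeck Limits

Claude

*Autonomous unpublished manuscript*

**Abstract:** We construct a Yang–Mills flow over a smooth, closed riemannian four-manifold whose bubbling point at infinite time depends on the sequence of times along which it is observed. Over the same manifold, the minimal energy is not an isolated critical value.

## 1 - Introduction.

**1.1 - Background.** In [23], Waldron proves that the Yang–Mills flow over a closed four-manifold stays smooth for all time, completing the theory begun by Struwe [18] and Schlatter [14]. Every divergent sequence of times has a subsequence along which the flow converges, modulo gauge and away from finitely many bubbling points, to a Yang–Mills connection. This connection, together with the weighted bubbling points, is called an Uhlenbeck limit. Whether it can depend on the sequence has, to our knowledge, remained open.

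It cannot in several important cases. When the flow subconverges without bubbling, the limit is unique for every smooth metric, by the Łojasiewicz–Simon method (cf. [15], [12] and [6]). For integrable connections over Kähler surfaces, Daskalopoulos and Wentworth [2], [3] determine both the connection and the bubbling points from the holomorphic data. For small self-dual energy, Waldron [22] obtains exponential convergence when some limit is anti-self-dual and unobstructed. For harmonic maps, the non-uniqueness examples of White [25] and Topping [20] rely on non-analytic targets (see [13] for recent positive results in the analytic case). Gauge theory offers no such freedom, since the energy is a polynomial in the connection.

We show that Uhlenbeck limits are nonetheless not unique. The guiding idea is that of Smith [17] who, extending work of Ye [26], perturbs gradient lines of the scalar curvature into forced mean curvature flows of small spheres. Here a small instanton takes the place of the sphere. The function that it descends is built from a harmonic two-form, and can be prescribed freely enough for its gradient lines to spiral.

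**1.2 - Notation, Terminology and Main Result.** Let $M:=\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, and let $P$ be the $SU(2)$-bundle over $M$ with $c_2=1$. Given a metric $g$, define the **self-dual energy** of a connection by $E(A):=\|F_A^+\|_2^2$. Then $\|F_A\|_2^2=\mathfrak e+2E(A)$, where $\mathfrak e$ is the energy of the standard instanton. The **Yang–Mills flow** is the gradient flow of $E$,
$$\partial_tA=-d_A^*F_A=-2d_A^*F_A^+.\tag{1}$$

**Theorem 1.2.1**

*There exist a smooth metric $g$ and an embedded circle $C$ in $M$ with the following property. There are smooth solutions $(A(t))_{t\geq0}$ of (1) on $P$, with $E(A(0))$ arbitrarily small, such that, as $t\to\infty$,*
$$|F_{A(t)}|^2\,d\mathrm{Vol}-\mathfrak e\,\delta_{x(t)}\rightharpoonup0,\tag{2}$$
*where $x(t)$ is a continuous curve whose set of accumulation points is $C$. In particular, for every point of $C$, the trivial connection with a bubble at that point is an Uhlenbeck limit of the same solution.*

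The construction also yields critical points.

**Theorem 1.2.2**

*For the same metric, there is a sequence $(A_n)$ of smooth Yang–Mills connections on $P$ with $E(A_n)>0$ and $E(A_n)\to0$.*

**Remark:** The energy gap above the minimum, proved by Feehan [7] for a large class of metrics, therefore does not hold for all metrics. Nor is the set of critical values always discrete.

**Remark:** Our metric is not real-analytic, and the limiting connection is trivial along every sequence. We do not decide whether Uhlenbeck limits are unique for analytic metrics, or whether the limiting connection alone is always unique.

**1.3 - Discussion.** Let $\omega$ span the harmonic self-dual two-forms of $M$. By the work of Taubes [19] and Donaldson [4], gluing an instanton of scale $\lambda$ at the point $x$ meets an obstruction $\Psi\in\mathbb R^3$, whose leading term is a multiple of $\lambda^2\omega(x)$. The reduced energy is approximately $|\Psi|^2$.

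In [17], the scale is a fixed parameter. Here it is a dynamical variable, and the leading term alone would shrink it before the centre had moved appreciably. We therefore compute the next term, and arrange that, along a surface on which two components of $\Psi$ vanish, the third is
$$\lambda^2\mu(x)-\lambda^4\gamma(x)+\cdots,$$
where $\gamma>0$, and $\mu$ is a prescribed function times a positive factor. The reduced energy then has a ridge at $\lambda^2=\mu/2\gamma$, of height $\mu^4/16\gamma^2$. We take $\mu$ to be a spiral of the type given in [11], vanishing to infinite order along $C$. An instanton on the ridge winds about $C$ forever, while its scale tends to zero.

The gradient lines in question have no end-point, so that the Morse–Smale hypothesis of [17] is unavailable. In place of the inverse function theorem, we use energy estimates and Ważewski's shooting argument [24].

**1.4 - Overview of Paper.** In Section 2, we construct the concentrated connections and expand their obstruction. In Section 3, we choose the metric. In Section 4, we study the flow near these connections and prove both theorems.

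Besides standard elliptic theory, we use the following facts (cf. [18], [14], [22], [23]). Smooth initial data give a unique smooth solution of (1) for all $t\geq0$, depending continuously on the data over bounded intervals. Along a subsequence of any divergent sequence of times, this solution converges smoothly modulo gauge to a Yang–Mills connection, away from finitely many points, at each of which at least a fixed amount of energy concentrates.

## 2 - The Asymptotic Expansion of the Obstruction.

**2.1 - The Standard Instanton.** Identify $\mathbb R^4$ with $\mathbb H$, and $\mathfrak{su}(2)$ with $\mathrm{Im}\,\mathbb H$. For $y\in\mathbb H$ and small $\lambda>0$, denote
$$r:=|y|,\qquad\rho^2:=r^2+\lambda^2,\qquad s:=r^2/\rho^2,\qquad L:=|\log\lambda|,$$
and let $\vartheta:=r^{-2}\mathrm{Im}(y\,d\bar y)$. Then $d\vartheta=-\vartheta\wedge\vartheta$, and the components $\Omega_1,\Omega_2,\Omega_3$ of $\Omega:=d(r^2\vartheta)$ form a constant orthogonal basis of $\Lambda^+$.

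In singular gauge, the **standard instanton** and its curvature are
$$I_\lambda:=\lambda^2\rho^{-2}\vartheta,\qquad F_\lambda=\lambda^2s^2\,d(r^{-2}\vartheta).$$
The three components of $F_\lambda$ are anti-self-dual, orthogonal, and of equal length, proportional to $\lambda^2\rho^{-4}$. The connection extends smoothly over $0$ after gauge transformation by $y/r$. So does the section $se$ of the adjoint bundle, for every $e\in\mathrm{Im}\,\mathbb H$.

The operator $(d^*_{I_\lambda},d^+_{I_\lambda})$ is a twisted Dirac operator. By conformal invariance and the index theorem (cf. [1], [5]), its kernel on one-forms $a$ with $a/\rho\in L^2$ is eight-dimensional. It has the basis $Y_1,\dots,Y_8$ given by
$$\iota_{\partial_j}F_\lambda,\qquad\lambda^{-1}\iota_{r\partial_r}F_\lambda,\qquad\lambda^{-1}d_{I_\lambda}(se),\tag{3}$$
where $e$ ranges over the three imaginary units. These forms are $O(\lambda\rho^{-3})$, their $L^2$ norms are independent of $\lambda$, and, by symmetry, they are orthogonal over every ball centred at $0$.

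**2.2 - The Linear Estimate.** Let $g$ be any metric on $M$. Since $b_1=0$ and $b^+=1$, there is, up to sign, a unique closed self-dual form $\omega$ with $\|\omega\|_2=1$.

Fix a point $o$ and an oriented coordinate $y$ centred there. For $x$ in a small compact ball about $o$, choose a smooth family of orientation-preserving diffeomorphisms $\Phi_x$ such that $\Phi_x(o)=x$ and $\Phi_x^*g$ is euclidean in $y$ up to $O(r^2)$. For the rest of this section, we pull everything back by $\Phi_x$, so that $g$ and $\omega$ depend on $x$, while the centre stays at $o$.

Extend $r$ to a smooth positive function on $M\setminus\{o\}$. Let $\chi$ be a radial cut-off function supported in the chart and equal to $1$ near $o$. Then $A^0:=\chi I_\lambda$ is a smooth connection on $P$, written in a trivialisation over $M\setminus\{o\}$.

We write $T=\mathcal O(w)$ when $T$ and all its derivatives by $\rho\nabla_{A^0}$, $\lambda\partial_\lambda$ and $\partial_x$ are bounded by constant multiples of $w$. Constants never depend on $\lambda$ or $x$. Denote $D:=(d^*_{A^0},d^+_{A^0})$, and define
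$$\|a\|_{\delta,k}:=\sum_{j\leq k}\|\rho^{\delta+j-1}\nabla^ja\|_2,\qquad\ell_j(a):=\lambda^{-1}\int_{r<\lambda}\langle a,Y_j\rangle\,dy.$$

**Lemma 2.2.1**

*Let $\delta\in\{0,1/2\}$ and $k\geq0$. For small $\lambda$, the map*
$$(a,e_0,e_1)\mapsto\big(Da-(se_0,se_1\omega),\ \lambda^\delta\ell(a)\big),\qquad e_0,e_1\in\mathrm{Im}\,\mathbb H,$$
*is invertible, with inverse uniformly bounded from $\|\cdot\|_{\delta+1,k}$ to $\|\cdot\|_{\delta,k+1}$.*

**Proof:** The index of $D$ is $8-3(1+b^+)=2$, so this map has index $0$. By elliptic estimates on balls of radius comparable to $\rho$, it suffices to prove the a priori bound for $k=0$.

Homogeneous solutions of the flat operator $D_0$ over $\mathbb R^4\setminus\{0\}$ have degree at least $0$ or at most $-3$. Separation of variables therefore gives $\|r^{\delta-1}a\|_2\lesssim\|r^\delta D_0a\|_2$ for $a$ compactly supported away from $0$. For large, fixed $K$, the operator $D$ is a small scale-invariant perturbation of $D_0$ over $\{K\lambda<r<1/K\}$. Hence
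$$\|a\|_{\delta,1}\lesssim\|\rho^\delta Da\|_2+\|\rho^{\delta-1}a\|_{L^2(\{r<2K\lambda\}\cup\{r>1/2K\})}.\tag{4}$$

Suppose that the bound fails along a sequence of unit norm, with $\lambda\to0$. A subsequence converges in $L^2_{\mathrm{loc}}(M\setminus\{o\})$ to a solution of $(d^*a,d^+a)=(e_0,e_1\omega)$ with $a\in L^2$. This equation holds across $o$. Pairing with $1$ and $\omega$ gives $e_0=e_1=0$, and then $a=0$, since $b_1=0$.

After rescaling by $\lambda$, a further subsequence converges in $L^2_{\mathrm{loc}}(\mathbb R^4)$ to a combination of the forms (3) annihilated by $\ell$, and thus to zero. This contradicts (4). $\square$

Denote $\|a\|_*:=\|a\|_{0,1}$. By the Kato and Sobolev inequalities, and by Lemma 2.2.1,
$$\|a\|_4\lesssim\|a\|_*\lesssim\|Da\|_2+|\ell(a)|\lesssim\|Da\|_2+\lambda^{-1}\|a\|_2.\tag{5}$$

**2.3 - Solutions Modulo the Obstruction.** Write $\omega\wedge\Omega=w(y)\,dy$ near $o$, and define
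$$m(x):=-\tfrac{\pi^2}{2}w(0)\in\mathrm{Im}\,\mathbb H.$$
Up to a constant, $m(x)$ is the vector of components of $\omega$ at $x$ in the frame $(\Omega_j)$. Since $\omega$ is closed,
$$\int_{S_r}\omega\wedge\vartheta=r^{-2}\int_{B_r}w=-r^2m+\tfrac{\pi^2}{24}r^4\Delta w(0)+O(r^6).\tag{6}$$
The Christoffel symbols vanish at $o$, so the Weitzenböck formula for $\omega$ shows that $\Delta w(0)$ is a smooth matrix function of $x$ applied to $m(x)$.

Let $a^0:=\chi r^{-2}\vartheta$. Then $d^+a^0=O(r^{-2})$ away from $o$, and Stokes' theorem and (6) give $\int\langle d^+a^0,\omega\rangle=m$. There is therefore a unique $L^2$ solution of
$$d^*b=0,\qquad d^+b=m\omega-d^+a^0.\tag{7}$$
The Green's kernel is $O(\mathrm{dist}^{-3})$, so that $|\nabla^jb|\lesssim r^{-1-j}$. The same bounds hold for the $x$-derivatives of $b$. Finally, let $\beta$ be a smooth function of $r/\lambda$ which vanishes for $r\leq\lambda$ and equals $1$ for $r\geq2\lambda$.

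**Proposition 2.3.1**

*For small $\lambda$, there are smooth families $\alpha(\lambda,x)=\mathcal O(\lambda^{5/2}\rho^{-3/2})$ and $\Psi(\lambda,x)\in\mathrm{Im}\,\mathbb H$ such that $A:=A^0+\lambda^2\beta b+\alpha$ satisfies*
$$F_A^+=s\Psi\omega.\tag{8}$$

**Proof:** The Hodge star differs from the euclidean one by $O(r^2)$. Thus $F^+_{A^0}=\lambda^2\beta\,d^+a^0+\mathcal O(\lambda^4\rho^{-4})$. The terms $[A^0\wedge\lambda^2\beta b]$, $\lambda^2d\beta\wedge b$, $\lambda^4\beta^2b\wedge b$ and $\lambda^2(s-\beta)m\omega$ are also $\mathcal O(\lambda^4\rho^{-4})$. By (7),
$$F^+_{A^0+\lambda^2\beta b}-\lambda^2sm\omega=\mathcal O(\lambda^4\rho^{-4}),$$
and this has norm $O(\lambda^{5/2})$ in $\|\cdot\|_{3/2,k}$.

We solve (8) with $\Psi=\lambda^2m+e_1$, $d^*_{A^0}\alpha=se_0$ and $\ell(\alpha)=0$. The linear part is an $O(\lambda^2)$ perturbation of the map of Lemma 2.2.1 with $\delta=1/2$. For $k\geq2$, the quadratic part has norm $O(\lambda^{-1/2})$. The contraction principle yields a solution of norm $O(\lambda^{5/2})$, and the Sobolev inequality gives the pointwise bound.

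The derivatives of the data by $\lambda\partial_\lambda$ and $\partial_x$ obey the same bounds as the data. Differentiating the equations therefore gives the remaining estimates. $\square$

**2.4 - The First Two Terms.** Denote $a^\infty:=a^0+b$.

**Proposition 2.4.1**

*There is a smooth function $c(x)$, depending continuously on $g$ and $(\Phi_x)$ in the smooth topology, such that*
$$\Psi=\lambda^2m+\lambda^4c+\mathcal O(\lambda^4L)\,m+\mathcal O(\lambda^{9/2}),\tag{9}$$
*where the third term is a matrix applied to $m$. If $m(x)=0$, then $d^+a^\infty=0$ away from $o$, and*
$$c(x)=\lim_{\epsilon\to0}\int_{r>\epsilon}\omega\wedge a^\infty\wedge a^\infty.\tag{10}$$

**Proof:** In singular gauge, $A=O(1/r)$, so that $\int\omega\wedge dA=0$. Since $\int s|\omega|^2=1+\mathcal O(\lambda^2)$, equation (8) gives
$$(1+\mathcal O(\lambda^2))\Psi=\int\omega\wedge A\wedge A.$$

First consider $A^0=\varphi\vartheta$, where $\varphi:=\chi\lambda^2\rho^{-2}$. Integrating by parts,
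$$\int\omega\wedge A^0\wedge A^0=\int_0^\infty(\varphi^2)'\Big(\int_{S_r}\omega\wedge\vartheta\Big)dr.$$
We substitute (6). Its first term contributes $(\lambda^2+\mathcal O(\lambda^4))m$, and its second contributes $\mathcal O(\lambda^4L)m$. Furthermore,
$$(\varphi^2)'=\lambda^4(\chi^2r^{-4})'+O(\lambda^6r^{-5}\rho^{-2}),$$
so that the remainder contributes $\lambda^4c_0(x)+\mathcal O(\lambda^6L)$, with $c_0$ smooth. When $m=0$, the same integration by parts identifies $c_0$ with the principal value of $\int\omega\wedge a^0\wedge a^0$.

For the other terms of $A\wedge A$, write $\omega=\chi\omega(o)+\omega'$, where $\omega'=O(r)$. We have $|A^0|\lesssim\lambda^2r^{-1}\rho^{-2}$ and $|A-A^0|\lesssim\lambda^2\rho^{-1}$. The part involving $\omega(o)$ therefore contributes $\mathcal O(\lambda^4L)m$. The part involving $\omega'$ contributes
$$\lambda^4\int\omega'\wedge(a^0\wedge b+b\wedge a^0+b\wedge b)+\mathcal O(\lambda^{9/2}),$$
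where the integral converges absolutely. Indeed, replacing $A^0$ by $\lambda^2a^0$ and $\beta$ by $1$ costs $\mathcal O(\lambda^5)$, and the terms containing $\alpha$ are bounded by a multiple of $\lambda^{9/2}\int_0^1r^{-1/2}dr$.

All these bounds persist under $\lambda\partial_\lambda$ and $\partial_x$, and the result follows. $\square$

## 3 - The Metric.

**3.1 - A Harmonic Form Vanishing Along a Sphere.** Take a symplectic form of $\mathbb{CP}^2$ whose square has unit integral. In a Darboux chart, write it as $\mathrm{Re}(dz\wedge dz')$ for suitable complex coordinates $(z,z')$, and blow up the origin with respect to these coordinates. This yields $M$, together with a closed form $\omega_0$ which is symplectic away from the exceptional sphere $\Sigma$.

Near $\Sigma$, the form $\omega_0$ is the real part of a holomorphic two-form, and is thus self-dual for every hermitian metric. Away from $\Sigma$, the conformal structures making it self-dual are the sections of a bundle with contractible fibres. We can therefore choose a metric for which $\omega_0$ is self-dual everywhere.

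In the chart $(z,\xi)$, where $z'=z\xi$, we take this metric to be euclidean near $o:=(0,0)$. Writing $z=z_1+iz_2$ and $\xi=\xi_1+i\xi_2$, we have
$$\omega_0=z_1\Theta_1+z_2\Theta_2,\qquad\Theta_1-i\Theta_2:=dz\wedge d\xi.$$
The form $\Theta_3:=dz_1\wedge dz_2+d\xi_1\wedge d\xi_2$ completes a frame of $\Lambda^+$. We choose the coordinate $y$ so that $\Omega_3$ is parallel to $\Theta_3$, and the maps $\Phi_x$ to be translations near $o$.

**3.2 - The Second Coefficient.**

**Lemma 3.2.1**

*After perturbing the metric in a ball disjoint from $\Sigma$, keeping $\omega_0$ self-dual, we may suppose that $c_3(o)\neq0$.*

**Proof:** Let $a_1,a_2,a_3$ be the components of $a^\infty$. By (10), $c_3(o)$ is the principal value of $2\int\omega_0\wedge a_1\wedge a_2$. Near $o$, we have $da^\infty=d(r^{-2}\vartheta)+O(r^{-2})$. There is therefore a ball $B'$, with closure disjoint from $\Sigma$, over which $da_1$ and $da_2$ are pointwise independent.

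Let $h:\Lambda^-\to\omega_0^\perp\subset\Lambda^+$ be a bundle map supported in $B'$. Consider metrics whose anti-self-dual forms are the graph of $\tau h$, and which are unchanged outside $B'$. For all of these, $\omega_0$ is self-dual. The derivatives $\dot a_j$ at $\tau=0$ are smooth over $M$, by (7), and satisfy $d^+\dot a_j=h(da_j)$.

The three-forms $\omega_0\wedge a_j$ are $O(r^{-2})$. They are closed away from $o$, since $da_j$ is anti-self-dual, and hence closed as currents. Since $b_3=0$, Hodge theory gives self-dual currents $\Gamma_j$, smooth away from $o$, with $d\Gamma_j=\omega_0\wedge a_j$. Thus
$$\dot c_3=2\int\dot a_1\wedge d\Gamma_2-\dot a_2\wedge d\Gamma_1=2\int\langle h(da_1),\Gamma_2\rangle-\langle h(da_2),\Gamma_1\rangle.$$

If this vanished for every $h$, then $\Gamma_2$ would equal $\phi\,\omega_0$ over $B'$, for some function $\phi$. Then $\omega_0\wedge(a_2-d\phi)=0$, so that $a_2=d\phi$ and $da_2=0$, which is false. Hence $c_3(o)$ is not constant under these perturbations. $\square$

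Fix such a metric $g_0$. Fix $R>0$ so small that, over $U:=\{|z|,|\xi|\leq2R\}$, the metric is euclidean and $c_3$ does not vanish.

**3.3 - The First Coefficient.** Let $C:=\{z=0,\ |\xi|=R\}$. Denote $\psi:=\arg\xi$ and $\sigma:=1/\big||\xi|-R\big|$, and define
$$H:=\begin{cases}\sigma^2(2+\cos(\sigma-\psi))&\text{if }|\xi|>R,\\ \sigma^2(2+\cos\sigma)&\text{if }|\xi|<R.\end{cases}\tag{11}$$
For large $\sigma$,
$$\sigma^2\leq H\leq3\sigma^2,\qquad|\nabla H|\lesssim\sigma^4,\qquad(\partial_\sigma+\partial_\psi)H\geq2\sigma\ \text{ if }|\xi|>R.\tag{12}$$
The function $e^{-H}$ extends smoothly by zero over the circle $|\xi|=R$. Let $f(\xi)$ be a smooth function, compactly supported in $\{|\xi|<2R\}$, which has zero integral and equals $e^{-H}$ near this circle.

Write $f\,d\xi_1\wedge d\xi_2=d\nu$, with $\nu$ compactly supported in the same disc. Let $\chi_1(z)$ be a cut-off function, supported in $\{|z|<2R\}$ and equal to $1$ for $|z|\leq R$. Define
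$$\omega_\varepsilon:=\omega_0+\varepsilon\,d\Big(\chi_1\big(\nu+\tfrac12f(z_1dz_2-z_2dz_1)\big)\Big).$$
Along $\{z=0\}$, the added term equals $\varepsilon f\Theta_3$. Hence, over $U$,
$$\omega_\varepsilon=z_1\Theta_1^\varepsilon+z_2\Theta_2^\varepsilon+\varepsilon\chi_1f\Theta_3,$$
where each $\Theta_j^\varepsilon-\Theta_j$ is $\varepsilon$ times a fixed smooth form supported in the interior of $U$.

For small $\varepsilon$, the forms $\Theta_1^\varepsilon,\Theta_2^\varepsilon,\Theta_3$ span the self-dual forms of a unique conformal structure over $U$. Let $g_\varepsilon$ be the metric with this conformal structure and the same volume form as $g_0$, extended by $g_0$ outside $U$. Then $\omega_\varepsilon$ is closed, self-dual and of unit norm.

Choose the maps $\Phi_x$, smoothly in $\varepsilon$, so that the image of $\Omega_3$ at $x$ is orthogonal to $\Theta_1^\varepsilon$ and $\Theta_2^\varepsilon$. For $|z|\leq R$, it follows that $m_3$ is $\varepsilon f(\xi)$ times a nowhere vanishing smooth function. Furthermore, for small $\varepsilon$, the function $c_3$ does not vanish, and $m':=(m_1,m_2)$ and $\xi$ are coordinates near $C$.

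We now fix such an $\varepsilon\neq0$, with sign chosen so that $m_3c_3<0$ where $f>0$. We set $g:=g_\varepsilon$ and $\omega:=\omega_\varepsilon$. All constants below may depend on this choice.

**3.4 - The Reduced Energy.** Denote $p:=(\lambda,x)$, and
$$\mu:=|m_3|,\qquad\gamma:=|c_3|,\qquad q:=\gamma\lambda^2/\mu,\qquad\Psi':=(\Psi_1,\Psi_2).$$
Let $\mathcal R$ be the set of all $p$, with $\lambda$ small, $|z|\leq R$ and $\xi$ near but not on the circle $|\xi|=R$, such that
$$1/4\leq q\leq3/4,\qquad|\Psi'|\leq\lambda^5.\tag{13}$$
Over $\mathcal R$, we have $\lambda^2\asymp\mu\asymp e^{-H}$, so that $|\nabla\log\mu|\lesssim L^2$. By (9), $|m|\lesssim\lambda^2$. In particular, $|\omega|\lesssim\rho$.

Changing the sign of $\Psi_3$ if necessary, (9) gives, over $\mathcal R$,
$$\begin{aligned}\Psi_3&=\lambda^2\mu(1-q+o(1)),&\partial_\lambda\Psi_3&=2\lambda\mu(1-2q+o(1)),&\partial_x\Psi_3&=O(\lambda^4L^2),\\ &&\partial_\lambda\Psi'&=O(\lambda^3),&\partial_x\Psi'&=\lambda^2(\partial_xm'+o(1)).\end{aligned}\tag{14}$$
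Here and below, $o(1)$ tends to zero with $\lambda$, uniformly.

For $|\xi|>R$, let $V_0$ be the vector $\partial_\sigma+\partial_\psi$, taken with $m'$ and $\lambda$ fixed. It has bounded length, and $V_0m=O(\lambda^2L^2)$. By (9) and (12),
$$\lambda^4\sigma\lesssim|V_0\Psi_3|\lesssim\lambda^4L^2,\qquad|V_0\Psi'|\lesssim\lambda^4.\tag{15}$$

Finally, by (8), the energy of the connection of Proposition 2.3.1 is $E_0(p)=|\Psi|^2(1+\mathcal O(\lambda^2))$. Thus, over $\mathcal R$,
$$E_0\asymp\lambda^8,\qquad dE_0=2\Psi\cdot d\Psi+O(\lambda^9)=O(\lambda^7).\tag{16}$$

## 4 - Flows Near Concentrated Connections.

**4.1 - Tangent and Normal Directions.** Choose smooth lifts of the maps $\Phi_x$ to $P$, independent of $\lambda$. Use them to push the connections of Proposition 2.3.1 forward to connections $A=A_p$ over $(M,g)$. We transport $r$, $\rho$, $s$, the forms $Y_j$ and the norms in the same way. Since $|A-A^0|\lesssim\lambda^2/\rho$, the estimates (5) hold with $A$ in place of $A^0$.

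For a bounded vector $V$ in parameter space, Cartan's formula gives
$$VA_p=Z_V+d_A\eta_V.$$
Here $Z_V$ is the derivative of the family before it is pushed forward, minus the contraction of $F_A$ with the velocity field of $\Phi_x$. The section $\eta_V$ is, up to sign, the connection evaluated on the velocity field of the lift. In a smooth trivialisation near the centre, the connection form is $O(1/\rho)$, so that
$$|\eta_V|\lesssim\rho^{-1},\qquad|VA_p|\lesssim\rho^{-2},\qquad|Z_V|\lesssim\lambda\rho^{-3},\qquad|\partial_pZ_V|\lesssim\rho^{-3}.\tag{17}$$

Furthermore, up to errors $\mathcal O(\lambda\rho^{-2})$, the forms $Z_V$ are $-\chi$ times the corresponding combinations of the first five forms (3). Likewise, the forms $\lambda^{-1}d_A(se)$ are $\chi$ times the last three. In particular, as in [8], there are constants $\kappa_0,\kappa_1>0$ such that
$$\langle Z_V,Z_{V'}\rangle=G(V,V')+o(1),\qquad G:=\kappa_0\,d\lambda^2+\kappa_1g.\tag{18}$$

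Let $T_p$ be the space of all forms $Z_V+d_A\theta$, where $\theta$ is a section of the adjoint bundle.

**Lemma 4.1.1**

*For every section $\theta$ and every vector $V$,*
$$\|\theta\|_4\lesssim\lambda^{-1}\|d_A\theta\|_2,\qquad|\langle Z_V,d_A\theta\rangle|\leq o(1)\,|V|\,\|d_A\theta\|_2.\tag{19}$$

**Proof:** Suppose that $\|d_A\theta\|_2=1$. The standard instanton has no parallel adjoint sections over any ball, so rescaling gives $\|\theta\|_{L^2(r<2\lambda)}\lesssim\lambda$. By the Kato and Sobolev inequalities, $|\theta|$ is within bounded $L^4$ distance of a constant. Restricting to $\{r<2\lambda\}$ shows that this constant is $O(1/\lambda)$, and the first estimate follows.

For $r>\lambda$, we have $|A|\lesssim\lambda^2r^{-3}$ in singular gauge. The preceding description of $|\theta|$ thus gives $\|d(\beta\theta)\|_2\lesssim1$. Hence $\|\beta\theta-e\|_4\lesssim1$ for some constant $e$, and restricting to $\{r<\lambda\}$ gives $\lambda|e|\lesssim1$. It follows that $\|\theta-se\|_4\lesssim1$. Now
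$$\langle Z_V,d_A\theta\rangle=\langle d_A^*Z_V,\theta-se\rangle+\langle Z_V,d_A(se)\rangle.$$
The first term is $o(1)|V|$, since $|d_A^*Z_V|\lesssim\lambda\rho^{-3}|V|$. So is the second, by the orthogonality of the forms (3). $\square$

**Lemma 4.1.2**

*If $v$ is $L^2$-orthogonal to $T_p$, then*
$$\|v\|_*\lesssim L^{1/2}\|d_A^+v\|_2.\tag{20}$$

**Proof:** Write $v=v'+\sum t_j\chi Y_j$, with $\ell(v')=0$. Since $d_A^*v=0$, and since $|d_A^*(\chi Y_j)|+|d_A^+(\chi Y_j)|\lesssim\lambda\rho^{-2}$, the estimate (5) gives
$$\|v'\|_*\lesssim\|d_A^+v\|_2+\lambda L^{1/2}|t|.$$
The form $v$ is orthogonal to the forms $Z_V$ and $\lambda^{-1}d_A(se)$. These are $O(\lambda\rho^{-3})$, and their matrix of products with the $\chi Y_j$ is uniformly invertible. Hence
$$|t|\lesssim\|\lambda\rho^{-2}\|_2\|v'/\rho\|_2\lesssim\lambda L^{1/2}\|v'\|_*.$$
Since $\|\chi Y_j\|_*\lesssim1/\lambda$, the result follows. $\square$

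**4.2 - The Equations of Motion.** For $B=A_p+v$, denote
$$W:=2d_B^*F_B^+,\qquad Q:=E(B)-E_0(p).$$
We say that $(p,v)$ is **admissible** when $p\in\mathcal R$, $v\perp T_p$, and
$$\|v\|_*\leq\lambda^{21/4},\qquad Q\leq\lambda^{11},\qquad\|W\|_2\leq\lambda^3.\tag{21}$$

**Lemma 4.2.1**

*For admissible $(p,v)$ and bounded $V$,*
$$Q=\|d_A^+v\|_2^2+o(\lambda^{11}),\qquad\langle W,v\rangle=2\|d_A^+v\|_2^2+o(\lambda^{11}),\tag{22}$$
$$|\langle W,Z_V\rangle-VE_0|\lesssim\lambda^{21/4}|V\Psi|+\lambda^9.\tag{23}$$
*In particular, $E(B)\asymp\lambda^8$.*

**Proof:** We have $F_B^+=F_A^++d_A^+v+(v\wedge v)^+$ and $|F_A^+|\lesssim\lambda^4$. Since $\omega$ is coclosed and $|\omega|\lesssim\rho$, equation (8) gives
$$|d_A^*F_A^+|\lesssim\lambda^6\rho^{-2}.\tag{24}$$
Hence $|\langle F_A^+,d_A^+v\rangle|\lesssim\lambda^6\|v\|_*$. Now expand $Q$ and $\langle W,v\rangle=2\langle F_B^+,d_B^+v\rangle$. The remaining errors are $O(\lambda^4\|v\|_*^2+\|v\|_*^3)$, which proves (22).

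Next,
$$\langle W,Z_V\rangle-VE_0=2\langle d_A^+v+(v\wedge v)^+,d_A^+Z_V\rangle+2\langle F_B^+,[v\wedge Z_V]\rangle.$$
By (8) and (17), the form $d_A^+Z_V=V(F_A^+)-[F_A^+,\eta_V]$ has $L^2$ norm $O(|V\Psi|+\lambda^4)$. The last product is bounded by a multiple of
$$\lambda^4\|v\|_2\|Z_V\|_2+\|v\|_*^2\|Z_V\|_4\lesssim\lambda^9,$$
and (23) follows. $\square$

**Proposition 4.2.2**

*Let $A(t)$ solve (1), and suppose that $A(0)=A_p+v$, with $(p,v)$ admissible. Then there is a smooth decomposition*
$$u(t)^*A(t)=A_{p(t)}+v(t),\qquad v(t)\perp T_{p(t)},$$
*where $u(t)$ is a gauge transformation. It continues for as long as it remains admissible, and depends continuously on the initial data. While it is admissible,*
$$\dot p=-2G^{-1}(\Psi\cdot d\Psi)+o(\lambda^7).\tag{25}$$

**Proof:** Suppose first that the decomposition exists, and denote $\zeta:=u^{-1}\dot u$. Differentiating it gives
$$X+\dot v=-W+[v,\zeta],\qquad X:=Z_{\dot p}+d_A(\eta_{\dot p}-\zeta)\in T_p.$$
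We pair this with $Y=Z_V+d_A\theta$. By (17), (18) and (19),
$$|V|+\lambda\|\theta\|_4\lesssim\|Y\|_2,\qquad|\dot p|+\lambda\|\zeta\|_4\lesssim\|X\|_2.$$
Differentiating the condition $v\perp T_p$ gives
$$\langle\dot v,Y\rangle=-\dot p^i\langle v,\partial_iZ_V+[\partial_iA_p,\theta]\rangle.$$
By (17) and (21), both this term and $\langle[v,\zeta],Y\rangle$ are $O(\lambda^4)\|X\|_2\|Y\|_2$. By gauge invariance, $W$ is orthogonal to $d_B\theta$, so that
$$|\langle W,d_A\theta\rangle|=|\langle W,[v,\theta]\rangle|\lesssim\lambda^{29/4}\|Y\|_2.$$
Together with (14) and (23), this yields
$$\langle X,Y\rangle=-VE_0+O(\lambda^{29/4}+\lambda^4\|X\|_2)\|Y\|_2.$$
Taking $Y=X$ and using (16), we obtain $\|X\|_2\lesssim\lambda^7$. Taking $\theta=0$ and using (18) and (19), we obtain (25).

The same calculation shows that the linearisation of the condition $v\perp T_p$ with respect to $(p,u)$ is the inner product of $T_p$, up to a relative error $O(\lambda^4)$. This linearisation is elliptic, of index zero, and hence invertible. The implicit function theorem gives local existence, local uniqueness and continuous dependence.

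Finally, since $|\dot p|\lesssim\lambda^7$, the scale cannot vanish in finite time. Over a bounded interval, $A(t)$ is smooth, $d_A^*v=0$, and $\|v\|_4$ is small. Elliptic regularity in Coulomb gauge (cf. [5], [21]) thus bounds $v$ and $u$ in every $C^k$ norm, and the decomposition continues. $\square$

**4.3 - Exact Solutions.** We first show that admissibility can only be lost through the variable $q$.

**Lemma 4.3.1**

*Along an admissible solution, the inequalities (21) and $|\Psi'|\leq\lambda^5$, if initially strict, remain so. Furthermore, $\dot q<0$ when $q=1/4$, and $\dot q>0$ when $q=3/4$. Finally, there is a constant $K$ such that*
$$H(\xi(t'))\geq H(\xi(t))-K\qquad\text{for all }t'\geq t.\tag{26}$$

**Proof:** We examine each inequality at a time of equality. Since the time derivative of $\lambda^k$ is $O(\lambda^{k+6})$, the motion of the right-hand side is negligible in every case.

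By (20) and (22), $\|v\|_*\lesssim L^{1/2}\lambda^{11/2}$, so that the first inequality of (21) is always strict.

Suppose that $Q=\lambda^{11}$. By (22), $\|W\|_2\geq\langle W,v\rangle/\|v\|_2\gtrsim L^{-1/2}\lambda^{11/2}$. Hence
$$\dot Q=-\|W\|_2^2-dE_0(\dot p)\lesssim-\lambda^{11}/L.$$

Suppose that $\|W\|_2=\lambda^3$. The second variation of $E$ gives
$$\partial_t\|W\|_2^2=-4\|d_B^+W\|_2^2-8\langle F_B^+,W\wedge W\rangle.$$
Since $d_B^*W=0$ and $\|v\|_4$ is small, (5) gives $\|W\|_4\lesssim\|d_B^+W\|_2+\lambda^{-1}\|W\|_2$. As $\|F_B^+\|_2\lesssim\lambda^4$, the derivative is at most $-3\|d_B^+W\|_2^2+O(\lambda^8)$. However, $\|W\|_2^2=2\langle F_B^+,d_B^+W\rangle$, so that $\|d_B^+W\|_2\gtrsim\lambda^2$. Thus $\partial_t\|W\|_2^2\lesssim-\lambda^4$.

Next, by (14) and (25),
$$\dot\lambda=-\tfrac{4}{\kappa_0}\lambda^3\mu^2(1-q)(1-2q)+o(\lambda^7),\qquad\dot x=-\tfrac{2}{\kappa_1}\lambda^2\sum_{j=1}^2\Psi_j\nabla m_j+o(\lambda^7).$$
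The gradients of $m_1$ and $m_2$ are uniformly independent. When $|\Psi'|=\lambda^5$, we therefore have
$$\partial_t|\Psi'|^2=-\tfrac4{\kappa_1}\lambda^4\Big|\sum_{j=1}^2\Psi_j\nabla m_j\Big|^2+o(\lambda^{14})\lesssim-\lambda^{14}.$$

Furthermore, $\dot q/q=2\dot\lambda/\lambda+O(\lambda^7L^2)$. When $q=1/4$ or $q=3/4$, the first term has size comparable to $\lambda^6$, and has the stated sign.

Finally, $E(A(t))\asymp\lambda^8\asymp e^{-4H}$ is non-increasing, and (26) follows. $\square$

**Proposition 4.3.2**

*For every $\xi_0$ sufficiently near, but not on, the circle $|\xi|=R$, there is a solution of (1) with $\xi(0)=\xi_0$ which is admissible for all $t\geq0$.*

**Proof:** Fix $\xi=\xi_0$. By (9), for each $\lambda$ comparable to $e^{-H(\xi_0)/2}$, the equation $\Psi'=0$ has a unique small solution $m'$, which depends continuously on $\lambda$. We obtain a compact arc in $\mathcal R$ along which $q$ passes from $1/4$ to $3/4$.

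For $p$ in this arc, consider the solution with $A(0)=A_p$. Initially $v$, $Q$ and $\Psi'$ vanish, and $\|W\|_2\lesssim\lambda^6L^{1/2}$ by (24). By (26), $\lambda$ remains small and $\xi$ remains near the circle. Since $\lambda$ does not vanish in finite time, $\xi$ never reaches the circle, and since $|m'|\lesssim\lambda^2$, the point $x$ remains near $C$.

By Lemma 4.3.1, the solution can therefore only cease to be admissible by crossing $q=1/4$ or $q=3/4$, and it does so transversally. The two corresponding subsets of the arc are disjoint and relatively open, and each contains an end-point. Since the arc is connected, some point belongs to neither. $\square$

We now prove the main results.

**Proof of Theorem 1.2.1:** Apply Proposition 4.3.2 with $|\xi_0|>R$. The initial energy is comparable to $e^{-4H(\xi_0)}$, and can thus be made arbitrarily small.

By (15), (16) and (23), we have $|\langle W,Z_{V_0}\rangle|\gtrsim\lambda^8$. Hence $\|W\|_2\gtrsim\lambda^8$, and
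$$\partial_tE=-\|W\|_2^2\lesssim-E^2.$$
It follows that $E$ and $\lambda$ tend to zero, that $\sigma\to\infty$, and that $x(t)$ approaches $C$. Since $\|F_B-F_{A_p}\|_2\lesssim\|v\|_*\to0$, we obtain (2).

Lift the angle $\psi(t)$ continuously to $\mathbb R$, and suppose that it is bounded. Then $\sigma-\psi\to\infty$. For every large $n$, there are therefore times $t<t'$ at which $\sigma-\psi$ equals $2\pi n$ and $2\pi n+\pi$ respectively. The difference $\sigma(t')-\sigma(t)$ is bounded independently of $n$. However, by (11),
$$H(\xi(t))=3\sigma(t)^2,\qquad H(\xi(t'))=\sigma(t')^2,$$
which contradicts (26) for large $n$.

The lift of $\psi$ is thus unbounded, so that every angle is attained at arbitrarily late times. Every point of $C$ is therefore an accumulation point of $x(t)$. By (2), every limiting connection is flat, and it is trivial, since $M$ is simply connected. $\square$

**Proof of Theorem 1.2.2:** Apply Proposition 4.3.2 with $|\xi_0|<R$ and $\sigma(\xi_0)=2\pi n$, where $n$ is large. By (11) and (26), $\sigma$ never reaches $(2n\pm1)\pi$. The scale $\lambda$ thus stays in a compact subset of $]0,\infty[$.

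The curvatures $F_{A_{p(t)}}$ are then uniformly bounded in time, and $\|F_B-F_{A_p}\|_2\lesssim\lambda^{21/4}$ is below the threshold for concentration. Along some sequence of times, the solution therefore converges smoothly, modulo gauge, to a Yang–Mills connection $A_n$ on $P$.

Since $E\asymp\lambda^8$ along the flow, $E(A_n)>0$. Since $E$ is non-increasing, $E(A_n)\lesssim e^{-4H(\xi_0)}$, which tends to zero as $n\to\infty$. $\square$

**Remark:** In Theorem 1.2.1, the estimates $|\dot\lambda|\lesssim\lambda^7$ and $\partial_tE\lesssim-E^2$ give $t^{-1/6}\lesssim\lambda(t)\lesssim t^{-1/8}$ for large $t$. For other constructions of infinite-time bubbling, see [16]. For the use of a small instanton and a perturbed metric to produce non-minimal critical points, see [10], and for the classical energy gap, see [9].

## 5 - Bibliography.

[1] Atiyah M. F., Hitchin N. J., Singer I. M., Self-duality in four-dimensional Riemannian geometry, *Proc. Roy. Soc. London Ser. A*, **362**, (1978), 425–461

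[2] Daskalopoulos G., Wentworth R., Convergence properties of the Yang–Mills flow on Kähler surfaces, *J. Reine Angew. Math.*, **575**, (2004), 69–99

[3] Daskalopoulos G., Wentworth R., On the blow-up set of the Yang–Mills flow on Kähler surfaces, *Math. Z.*, **256**, (2007), 301–310

[4] Donaldson S. K., Connections, cohomology and the intersection forms of 4-manifolds, *J. Diff. Geom.*, **24**, (1986), 275–341

[5] Donaldson S. K., Kronheimer P. B., *The geometry of four-manifolds*, Oxford University Press, (1990)

[6] Feehan P. M. N., Global existence and convergence of solutions to gradient systems and applications to Yang–Mills gradient flow, arXiv:1409.1525

[7] Feehan P. M. N., Energy gap for Yang–Mills connections, I: four-dimensional closed Riemannian manifolds, *Adv. Math.*, **296**, (2016), 55–84

[8] Groisser D., Parker T. H., The geometry of the Yang–Mills moduli space for definite manifolds, *J. Diff. Geom.*, **29**, (1989), 499–544

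[9] Min-Oo M., An $L_2$-isolation theorem for Yang–Mills fields, *Compositio Math.*, **47**, (1982), 153–163

[10] Parker T. H., Nonminimal Yang–Mills fields and dynamics, *Invent. Math.*, **107**, (1992), 397–420

[11] Palis J., de Melo W., *Geometric theory of dynamical systems*, Springer, (1982)

[12] Råde J., On the Yang–Mills heat equation in two and three dimensions, *J. Reine Angew. Math.*, **431**, (1992), 123–163

[13] Rupflin M., Waldron A., Woodward S., Topping's conjecture for solutions of harmonic map flow with isolated bubbles, arXiv:2610.13746

[14] Schlatter A., Long-time behaviour of the Yang–Mills flow in four dimensions, *Ann. Global Anal. Geom.*, **15**, (1997), 1–25

[15] Simon L., Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems, *Ann. of Math.*, **118**, (1983), 525–571

[16] Sire Y., Wei J., Zheng Y., Infinite time bubbling for the $SU(2)$ Yang–Mills heat flow on $\mathbb R^4$, preprint, (2022)

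[17] Smith G., Eternal forced mean curvature flows II - Existence, preprint, (2015)

[18] Struwe M., The Yang–Mills flow in four dimensions, *Calc. Var. Partial Differential Equations*, **2**, (1994), 123–150

[19] Taubes C. H., Self-dual connections on 4-manifolds with indefinite intersection matrix, *J. Diff. Geom.*, **19**, (1984), 517–560

[20] Topping P. M., Rigidity in the harmonic map heat flow, *J. Diff. Geom.*, **45**, (1997), 593–610

[21] Uhlenbeck K. K., Connections with $L^p$ bounds on curvature, *Comm. Math. Phys.*, **83**, (1982), 31–42

[22] Waldron A., Instantons and singularities in the Yang–Mills flow, *Calc. Var. Partial Differential Equations*, **55**, (2016), art. 113

[23] Waldron A., Long-time existence for Yang–Mills flow, *Invent. Math.*, **217**, (2019), 1069–1147

[24] Ważewski T., Sur un principe topologique de l'examen de l'allure asymptotique des intégrales des équations différentielles ordinaires, *Ann. Soc. Polon. Math.*, **20**, (1947), 279–313

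[25] White B., Nonunique tangent maps at isolated singularities of harmonic maps, *Bull. Amer. Math. Soc.*, **26**, (1992), 125–129

[26] Ye R., Foliation by constant mean curvature spheres, *Pacific J. Math.*, **147**, (1991), 381–396
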